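\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}\par\noindent}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{A large deviation approach to competing bootstrap percolation:\\
the Durrett--Steif transition and its Poisson--Voronoi limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two bootstrap percolation processes competing on $\Z^d$, $d\ge2$. Each node has $N$ neighbors, starts with one of two opinions chosen by a fair coin, and changes opinion when $\theta N$ of its neighbors disagree with it. Durrett and Steif (1993) predicted that, for large $N$, the final state consists of large unanimous regions whenever $1/2<\theta<3/4$. We prove this and identify the regions. On a scale $\exp((\Gamma(\theta)/d+o(1))N)$, where $\Gamma$ is a large deviation rate given by a variational formula, the final state converges to a randomly colored Poisson--Voronoi tessellation in an explicit norm. The result holds for every symmetric convex neighborhood and for synchronous, asynchronous, reversible and irreversible updates. In particular, the open Schelling model segregates for every intolerance in $(1/4,1/2)$.
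\end{abstract}

\noindent\emph{MSC 2020 Subject Classification}: 60K35, 60F10, 60D05.\\
\noindent\emph{Keywords}: Bootstrap Percolation, Large Deviations, Threshold Voter Model, Schelling Model, Poisson--Voronoi Tessellation.

\section{Introduction}

In bootstrap percolation, a node of a graph is activated once $r$ of its neighbors are active. It is a basic model for the adoption of opinions under peer pressure, and a basic tool in the study of spin systems \cite{AL,FSS}. On the random graph $G_{n,p}$ its typical behavior was determined by Janson, {\L}uczak, Turova and Vallier \cite{JLTV}. Its large deviations were determined by Torrisi, Garetto and Leonardi \cite{TGL} above the critical number of seeds, and by Angel and Kolesnik \cite{AK} below it.

One motivation given in \cite{TGL} for exponential estimates is the study of networks assembled from an unbounded number of well connected sub-graphs. In such a network a rare local cascade does occur somewhere, and it may then invade everything else. Large deviations thus decide the \emph{typical} outcome. We study this mechanism on a classical network of this kind, the lattice $\Z^d$ with a large interaction range, when two opinions compete. Each node has $N$ neighbors and a uniformly random initial opinion, and it switches when at least $r\approx\theta N$ neighbors disagree with it, where $\theta>1/2$.

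If repeated switches are allowed, this is the threshold voter system of Durrett and Steif \cite{DS}. They put forward the following picture for large $N$. Above a critical value $\theta_c$ almost no node ever switches, while for $1/2<\theta<\theta_c$ the final state is made of large unanimous regions. They found $\theta_c\approx0.647$ in dimension one. In dimension $d\ge2$ they proved the static behavior for $\theta>3/4$ and predicted $\theta_c=3/4$.

The same process is the open version of Schelling's segregation model \cite{Sch}, with intolerance $1-\theta$. For square neighborhoods in the plane, Immorlica, Kleinberg, Lucier and Zadomighaddam \cite{IKLZ} proved that the expected size of the unanimous region around a node is exponential in $N$ when the intolerance is slightly below $1/2$. Omidvar and Franceschetti \cite{OF} extended this to intolerance above $0.433$, and above $0.344$ for almost unanimous regions. Barmpalias, Elwes and Lewis-Pye \cite{BEL} proved static behavior below $1/4$, and takeover by one type for certain pairs of unequal intolerances. Holden and Sheffield \cite{HS} studied intolerance $1/2$, where no rare event is needed to start the evolution. To our knowledge, no clustering result was available for intolerance just above $1/4$, and the geometry of the final state had not been identified for any $\theta\in(1/2,3/4)$ with $d\geq2$.

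In this paper we treat the whole interval $1/2<\theta<3/4$ in every dimension $d\ge2$. We show that there is a length $L$ with
\[
\log L=(\Gamma(\theta)/d+o(1))N
\]
such that the final state, observed on the scale $L$, converges to the Voronoi tessellation of a Poisson process whose cells are colored by fair coins (Theorem \ref{thm:main}). We also obtain the time at which each location is converted. As a by-product, we show that if the two opinions have different thresholds, the one with the lower threshold takes over (Theorem \ref{thm:take}).

The proof has three parts. Firstly, we estimate the probability that the one-type bootstrap process produces a large cluster (Proposition \ref{prop:ld}). Secondly, we show that almost every such cluster starts a droplet that keeps growing, so that the large clusters form a Poisson process of sources. Both parts rest on an energy inequality (Lemma \ref{lem:energy}). Thirdly, we prove matching upper and lower bounds on the speed of the fronts, valid over exponentially long distances. Here the key fact is the convexity of a certain set of slopes, which we derive from Busemann's theorem.

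Several ingredients have antecedents. Lemma \ref{lem:AL} is the argument of Aizenman and Lebowitz \cite{AL}. The energy is the usual Lyapunov function of symmetric threshold rules \cite{GO,DS}. Optimization over radial density profiles was used by Falgas-Ravry and Sarkar \cite{FS} for the one-type process on random geometric graphs, where the analog of $3/4$ also appears. Gravner and Griffeath described threshold growth through half-space velocities \cite{GG1}, and obtained Poisson--Voronoi limits for a fixed irreversible rule started from sparse seeds \cite{GG2}. For synchronous updates, our convexity statement is the floating body theorem of Meyer and Reisner \cite{MR}.

Section \ref{sec:prel} defines the process, the rate $\Gamma$ and the norm. Section \ref{sec:res} states the results, Section \ref{sec:disc} explains them informally, and Section \ref{sec:proofs} proves them. The properties of the norm are derived in the Appendix.

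\section{Preliminaries}\label{sec:prel}

\subsection{The competing process}

Fix $d\ge2$ and a compact convex set $B=-B\subset\R^d$ of volume $1$. For $\rho\ge1$, the set of nodes is $\V:=\rho^{-1}\Z^d$. The neighbors of a node $x$ are the nodes of $x+B$, including $x$. Their number is $N=(1+o(1))\rho^d$. All limits are taken as $\rho\to\infty$, and the integer threshold $r=r(\rho)$ satisfies
\begin{equation}\label{eq:hyp}
r/N\to\theta\in(1/2,3/4).
\end{equation}
We put $\beta:=2\theta-1\in(0,1/2)$.

Initially the nodes receive independent uniform states in $\{+,-\}$. We denote by $X^\sigma$ the set of nodes with initial state $\sigma$. A node is \emph{unstable} if at least $r$ of its neighbors have the opposite state. Each node $x$ carries a delay $Y_x$. The delays are independent of each other and of the initial states, and their distribution function is either
\[
G(s)=\ind\{s\ge1\}\qquad\text{or}\qquad G(s)=(1-\mathrm e^{-s})\ind\{s\ge0\}.
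\]
The node $x$ switches when the total time it has spent unstable reaches $Y_x$. In the \emph{irreversible} version it then keeps its state forever. In the \emph{reversible} version it draws a new delay and continues.

The first choice of $G$ gives synchronous updates at integer times. The second gives the Markov process in which unstable nodes switch at rate one. (It is well defined because, in a short time interval, the nodes whose delay could expire form finite clusters.) The two reversible versions are the threshold voter automaton and the threshold voter model of \cite{DS}. Everything below applies to all four dynamics.

\subsection{The one-type process and its nuclei}

We write $D(x,t)$ for the closed Euclidean ball and put $b:=\max_{z\in B}|z|$. Distances are Euclidean unless otherwise stated.

For a finite $W\subset\V$ and a sign $\sigma$, let $A^\sigma(W)$ be the smallest set $A\subseteq W$ that contains every $x\in W$ with at least $r$ neighbors in $X^\sigma\cup A$. This describes $r$-neighbor bootstrap percolation in $W$ with seeds $X^\sigma$. The set $A^\sigma(W)$ can be built one node at a time, and it is increasing in $W$ and in $X^\sigma$. Its connected components are called \emph{clusters}.

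Let $\mathbb G:=\lceil\rho\rceil\V$, a sub-lattice whose spacing is at most $2$ and tends to $1$. Given a constant $\ell\ge2b+\sqrt d$, we call $z\in\mathbb G$ a \emph{$\sigma$-nucleus} if $A^\sigma(\V\cap D(z,3\ell))$ has a cluster of diameter larger than $\ell$. This event is increasing in $X^\sigma$ and depends only on the initial states in $D(z,3\ell+b)$.

\subsection{The rate and the norm}

Let $k:=\ind_B$, so that $k*u(x)=\int_{x+B}u$. A \emph{profile} is a measurable function $f:\R^d\to[1/2,1]$, thought of as a local density of positive nodes. Its cost is
\[
I(f):=\int_{\R^d}h(f(x))\,\mathrm dx,\qquad h(v):=\log2+v\log v+(1-v)\log(1-v).
\]
For a Borel set $A$ put $\Phi_{f,A}:=k*(f+(1-f)\ind_A)$, and define
\begin{equation}\label{eq:iter}
A_0:=\emptyset,\qquad A_{j+1}:=\{\Phi_{f,A_j}>\theta\},\qquad A_\infty:=\bigcup_jA_j.
\end{equation}
We call $f$ \emph{$\theta$-supercritical} if $A_\infty=\R^d$, and we set
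\[
\Gamma(\theta):=\inf\{I(f):\ f\text{ is $\theta$-supercritical}\}.
\]
Finally, let
\[
F(\xi,s):=\int_BG(\xi\cdot z+s)\,\mathrm dz,\qquad
\mathcal K:=\{\xi\in\R^d:F(\xi,0)\le\beta\},\qquad
\|x\|:=\max_{\xi\in\mathcal K}\xi\cdot x.
\]

\begin{Lemma}\label{lem:norm}
The function $F$ is continuous on $\R^d\times(-1,1)$. The set $\mathcal K$ is compact, convex and symmetric, its interior contains $0$, and $F(\cdot,0)<\beta$ in its interior. In particular, $\|\cdot\|$ is a norm.
\end{Lemma}

We write $\dist_*$ for the distance induced by $\|\cdot\|$. The abbreviation w.h.p.\ means with probability tending to $1$. The letter $C$ denotes constants that do not depend on $\rho$.

\section{Main results}\label{sec:res}

\subsection{The final state}

Let $\Pi^+$ and $\Pi^-$ be independent Poisson processes of unit intensity on $\R^d$. For $x\in\R^d$, let $\Delta(x):=\dist_*(x,\Pi^+\cup\Pi^-)$, and let $\chi(x)$ be the sign of the point that realizes this distance.

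\begin{Theorem}\label{thm:main}
Assume \eqref{eq:hyp}. There exist $a>0$ and $L=L(\rho)$, with
\[
N^{-1}\log L\to\Gamma(\theta)/d\in(0,\infty),
\]
for which the following holds. Fix $x_1,\dots,x_q\in\R^d$. Let $S_i$ be the first time at which a node of $D(Lx_i,\mathrm e^{aN})$ switches. Let $T_i$ be the first time at which all the nodes of this ball have the same state, and call this state $\chi_i$. Then w.h.p.\ each $T_i$ is finite and no node of the $i$-th ball switches after $T_i$. Moreover,
\[
\left(\chi_i,\frac{S_i}{L},\frac{T_i}{L}\right)_{1\le i\le q}\longrightarrow
\big(\chi(x_i),\Delta(x_i),\Delta(x_i)\big)_{1\le i\le q}\quad\text{in distribution.}
\]
\end{Theorem}

The following is an immediate consequence.

\begin{Corollary}\label{cor}
Assume \eqref{eq:hyp}. W.h.p.\ the final state is constant on $D(0,\mathrm e^{aN})$. For fixed $x$, the probability that the final states at $0$ and at the node nearest to $Lx$ agree tends to
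\[
\tfrac12+\tfrac12P\big(0\text{ and }x\text{ lie in the same Voronoi cell of }\Pi^+\cup\Pi^-\big).
\]
\end{Corollary}

Together with the static behavior for $\theta>3/4$ proved in \cite{DS}, this gives $\theta_c=3/4$ for $d\ge2$. Taking for $B$ a cube, it gives exponentially large unanimous regions in the open Schelling model, with high probability, for every intolerance in $(1/4,1/2)$. We do not treat the value $\theta=3/4$.

\begin{Theorem}\label{thm:take}
Suppose instead that a node in state $-\sigma$ is unstable when at least $r_\sigma$ of its neighbors have state $\sigma$, where $r_\pm/N\to\theta_\pm$ and $1/2<\theta_+<\min\{\theta_-,3/4\}$. Then there is $a>0$ such that w.h.p.\ all the nodes of $D(0,\mathrm e^{aN})$ have final state $+$.
\end{Theorem}

\subsection{Nucleation asymptotics}

The scale $L$ comes from the following large deviation estimate.

\begin{Proposition}\label{prop:ld}
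The function $\Gamma$ is finite, positive, continuous and strictly increasing on $(1/2,3/4)$. Under \eqref{eq:hyp} there is $\ell_0$, locally bounded in $\theta$, such that for every fixed $\ell\ge\ell_0$
\[
\lim_{\rho\to\infty}\frac1N\log P(0\text{ is a $+$-nucleus})=-\Gamma(\theta).
\]
\end{Proposition}

\section{Informal discussion}\label{sec:disc}

A typical node sees half of its neighbors disagree with it, and so it is stable. On $G_{n,p}$ with $np\gg\log n$ and $r\approx\theta np$, w.h.p.\ nothing happens at all. On the lattice, a negative node next to a large positive ball sees a fraction $\frac12+\frac14$ of positive neighbors. Large balls therefore grow when $\theta<3/4$. The cheapest way to create one costs $\mathrm e^{-\Gamma N}$, so droplets of either sign appear at mutual distance $\mathrm e^{\Gamma N/d}$. If they grow at equal speeds until they meet, they produce a Voronoi tessellation.

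Three difficulties stand in the way. The first is that small clusters are exponentially more frequent than droplets. We must exclude that they send out long thin fingers, and that a large cluster stops before it contains a large ball. Lemma \ref{lem:energy} does this: a region that has stopped growing has energy proportional to its volume, whereas growth in a typical environment creates almost no energy.

The second difficulty is that the dynamics is not monotone in time, so a nucleus might be spoiled by the opposite opinion. By Harris' inequality, however, conditioning on a positive nucleus can only make nearby negative excesses less likely.

The third difficulty is that stripes whose width is a large multiple of the range are stable. A collision of two droplets might therefore leave behind a finely mixed region of macroscopic size. To exclude this we show that \emph{no} front outruns a single droplet. If the node $x$ becomes unstable at time $\xi\cdot x$, then at that time a fraction $F(\xi,0)$ of its initially negative neighbors has switched. Thus $\partial\mathcal K$ is the set of slopes of planar fronts. Since $\mathcal K$ is convex, smoothing a distance function keeps its gradient in $\mathcal K$, and this gives a barrier for fronts of arbitrary shape. The assumption $d\ge2$ allows a droplet to go around the small clusters.

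\section{Proofs}\label{sec:proofs}

\subsection{Deviation bounds and two deterministic lemmas}

Put $\kappa:=\min\{\beta,1/2-\beta\}/4$. Every half-space bounded by a hyperplane through $0$ contains half of $B$. Hence we may fix $R$ such that
\begin{equation}\label{eq:R}
|(x+B)\cap D(0,t)|\ge1/2-\kappa\qquad\text{whenever $t\ge R$ and $|x|\le t$.}
\end{equation}
Since $1/2+\kappa<\theta$, for large $\rho$ this implies:
\begin{equation}\label{eq:stable}
\text{once a ball of radius at least $R$ is unanimous, none of its nodes switches again.}
\end{equation}
Let $\Lambda$ be a common Lipschitz constant for the functions $k*u$ with $0\le u\le1$.

An \emph{$\varepsilon$-cell} is a half-open cube of the grid $\varepsilon\Z^d$, where always $\varepsilon\sqrt d\le1$. A cell $Q$ contains $n_Q=(1+o(1))\varepsilon^dN$ nodes. The cells that meet the boundary of a convex subset of $x+B$ have total volume at most $C\varepsilon$. If $\hat f_Q$ is the fraction of the nodes of $Q$ that lie in $X^+$, the classical binomial estimates give
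\begin{equation}\label{eq:bin}
P\big(n_Qh(\max\{\hat f_Q,1/2\})\ge t\big)\le\mathrm e^{-t},\qquad
P(\hat f_Q\ge v)\ge\mathrm e^{-n_Qh(v)-o(N)},
\end{equation}
for $t>0$ and $v\in[1/2,1]$.

\begin{Lemma}\label{lem:AL}
Suppose that $A^\sigma(W)$ has a cluster of diameter larger than $\ell$. Then there is a $\sigma$-nucleus within distance $\sqrt d$ of $W$. Moreover, the cluster contains at least $\ell/(3b)$ nodes at mutual distances larger than $2b$.
\end{Lemma}

For an integrable $u:\R^d\to[0,1]$ define the energy
\[
\mathcal E_\gamma(u):=\gamma\int u-\frac12\int u\,(k*u).
\]
Expanding the quadratic term, for $w\ge0$ we have
\begin{equation}\label{eq:incr}
\int w\,\big(\gamma-k*(u+w)\big)\le\mathcal E_\gamma(u+w)-\mathcal E_\gamma(u)\le\int w\,(\gamma-k*u).
\end{equation}

\begin{Lemma}\label{lem:energy}
There is $c_1=c_1(\beta,R,B)>0$ with the following property. Let $\gamma\in[\beta/2,1]$, let $0\le u\le\bar u\le1$ be measurable with $u$ integrable, and put $Z:=\{k*\bar u\le\gamma\}$. Suppose that, whenever $u(x)>0$,
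\[
\dist(x,Z)\le R\qquad\text{and}\qquad\bar u=1\ \text{ on }D(x,R+b)\setminus Z.
\]
Then $\mathcal E_\gamma(u)\ge c_1\int u$.
\end{Lemma}

\noindent{\it Proof of Lemma \ref{lem:AL}.} Build $A^\sigma(W)$ one node at a time, and stop when a cluster of diameter larger than $\ell$ first appears. Its diameter is at most $2\ell+2b$. Each of its nodes was added using only $X^\sigma$ and earlier nodes of this same cluster. Hence any point of $\mathbb G$ within distance $\sqrt d$ of the cluster is a nucleus.

For the second claim, take a path in the cluster whose endpoints are at distance larger than $\ell$. The distance from the first endpoint visits every interval $(3bj,3bj+b]$ with $0\le3bj<\ell$. Choose one node for each such interval. \hfill$\square$

\medskip
\noindent{\it Proof of Lemma \ref{lem:energy}.} Let $\varphi:=\dist(\cdot,Z)$ and $u_t:=u\,\ind\{\varphi>t\}$ for $t\ge0$. We first show that
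\begin{equation}\label{eq:slide}
k*u_t(x)\le\gamma+\Lambda\max\{\varphi(x)-t,0\}\qquad\text{whenever }u(x)>0.
\end{equation}
Let $y$ be a point of the closed set $Z$ nearest to $x$, and let $v$ be the vector of length $\min\{t,\varphi(x)\}$ in the direction $y-x$. If $z\in x+B$ and $\varphi(z)>t$, then $z+v\in D(x,R+b)\setminus Z$, so that $\bar u(z+v)=1$. Therefore
\[
k*u_t(x)\le k*\bar u(x+v)\le k*\bar u(y)+\Lambda|x+v-y|,
\]
which gives \eqref{eq:slide}.

The function $u-u_0$ is supported in $Z$, where $k*u\le\gamma$. So \eqref{eq:incr} gives $\mathcal E_\gamma(u_0)\le\mathcal E_\gamma(u)$. By \eqref{eq:incr} and \eqref{eq:slide},
\[
\mathcal E_\gamma(u_{t+s})\le\mathcal E_\gamma(u_t)+\Lambda s\int(u_t-u_{t+s}).
\]
Summing over a partition of $[0,t]$ whose mesh tends to $0$, we get $\mathcal E_\gamma(u_t)\le\mathcal E_\gamma(u)$ for every $t$.

Now take $s:=\beta/(4\Lambda)$. Using \eqref{eq:slide} where $\varphi\le t+s$, and $k*u_t\le1$ elsewhere,
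\[
2\gamma\int u_t-2\mathcal E_\gamma(u)\le\int u_t\,(k*u_t)\le\Big(\gamma+\frac\beta4\Big)\int u_t+\int u_{t+s}.
\]
Hence $\frac\beta4\int u_t\le2\mathcal E_\gamma(u)+\int u_{t+s}$. In the same way, $\frac\beta4\int u\le2\mathcal E_\gamma(u)+\int u_0$. Since $u_t=0$ for $t\ge R$, chaining at most $R/s+2$ of these inequalities proves the claim. \hfill$\square$

\subsection{Proof of Proposition \ref{prop:ld}}

In the first two steps, $\theta'$ is any threshold such that $\beta':=2\theta'-1$ satisfies $|\beta'-\beta|\le\kappa$. The sets $A_j$ are those of \eqref{eq:iter} for $\theta'$, and the constants do not depend on $\theta'$.

\step{Step 1: A profile that is not supercritical activates a bounded volume.}
We shall use
\begin{equation}\label{eq:sand}
\tfrac12+\tfrac12k*\ind_A\le\Phi_{f,A}\le\tfrac12+\tfrac12k*\ind_A+k*(f-\tfrac12),\qquad
\int(f-\tfrac12)^2\le\tfrac12I(f).
\end{equation}
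If $I(f)<\infty$, then $k*(f-\frac12)$ vanishes at infinity, so $A_1$ is bounded. Since $A_{j+1}\subseteq A_1\cup(A_j+B)$, all the $A_j$ are bounded. They are also open and increasing. By monotone convergence, $A_\infty=\{\Phi_{f,A_\infty}>\theta'\}$, and so $A_\infty\supseteq\{k*\ind_{A_\infty}>\beta'\}$.

By \eqref{eq:R}, if $A_\infty$ contains a ball of radius $t\ge R$, then it contains the concentric ball of radius $t+\kappa/\Lambda$. Thus $f$ is supercritical as soon as $A_\infty$ contains a ball of radius $R$. Taking $f=1$ on $D(0,R+b)$ and $f=1/2$ elsewhere gives
\[
\Gamma(\theta')\le s_0-2,\qquad\text{where }s_0:=|D(0,R+b)|\log2+2.
\]
On the other hand, $A_1\ne\emptyset$ forces $I(f)\ge h(\theta')>0$ by Jensen's inequality.

Let $I(f)\le s_0$, and suppose that $f$ is not supercritical. Then Lemma \ref{lem:energy} applies with $\gamma=\beta'$, $\bar u=\ind_{A_\infty}$ and $u=\ind_{A_j}$. By \eqref{eq:sand}, we have $\beta'-k*\ind_{A_i}<2k*(f-\frac12)$ on $A_{i+1}$. Adding the sets $A_{i+1}\setminus A_i$ one after the other, and using \eqref{eq:incr} and the Cauchy--Schwarz inequality,
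\[
c_1|A_j|\le\mathcal E_{\beta'}(\ind_{A_j})\le2\int_{A_j}k*(f-\tfrac12)\le\sqrt{2s_0|A_j|}.
\]
Therefore $|A_\infty|\le V_0:=2s_0/c_1^2$.

We record one more fact. Suppose that $I(f)\le s_0$ and $\Phi_{f,A}>\theta'$ on $A$. By \eqref{eq:sand}, each $x\in A$ satisfies $|(x+B)\cap A|\ge\beta/4$ or $\int_{x+B}(f-\frac12)^2\ge(\beta/8)^2$. Consequently,
\begin{equation}\label{eq:sep}
\text{$A$ contains at most $C(|A|+1)$ points at mutual distances larger than $2b$.}
\end{equation}

\step{Step 2: Monotonicity and continuity.}
Let $f$ be $\theta'$-supercritical with $I(f)\le\Gamma(\theta')+1$. The profile $(1-\eta)f+\eta/2$ is supercritical for the threshold $(1-\eta)\theta'+\eta/2$. By convexity, its cost is at most $(1-\eta)I(f)$. Hence $\Gamma$ is strictly increasing.

Next, choose $j$ and a Borel set $A$ with $A_{j-1}\subseteq A\subseteq A_j$ and $|A|=V_0+1$. By \eqref{eq:sep}, $A+B$ is contained in a union $U$ of boundedly many balls of radius $4b$. Put $f':=f+\eta(1-f)\ind_U$. On $A$ we have
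\[
1-\Phi_{f',A_i}=(1-\eta)(1-\Phi_{f,A_i})\qquad\text{for every $i$.}
\]
By induction, the iteration for $f'$ with threshold $\theta'+\eta(1-\theta')$ covers $A$. Since $h$ is uniformly continuous, $I(f')-I(f)\to0$ uniformly as $\eta\to0$. As $|A|>V_0$, Step 1 shows that $f'$ is supercritical for this larger threshold when $\eta$ is small. Hence $\Gamma$ is continuous at $\theta$.

\step{Step 3: Upper bound.}
Fix a small $\eta>0$, and then $\varepsilon$ much smaller than $\eta$. Let $f:=\max\{\hat f_Q,1/2\}$ on each $\varepsilon$-cell $Q$ that meets $D(0,3\ell+b)$, and $f:=1/2$ elsewhere. Let $A_\infty$ correspond to $f$ and $\theta-\eta$, and let $A^\circ$ be the union of the cells contained in $A_\infty$.

A node of $D(0,3\ell)\setminus A^\circ$ shares its cell with a point $x'\notin A_\infty$. Its number of neighbors in $X^+\cup A^\circ$ is therefore at most
\[
N\big(\Phi_{f,A_\infty}(x')+C\varepsilon+o(1)\big)\le N(\theta-\eta+C\varepsilon+o(1))<r.
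\]
So $A^+(\V\cap D(0,3\ell))\subseteq A_\infty$. If $I(f)<\Gamma(\theta-\eta)$, then Step 1, \eqref{eq:sep} and Lemma \ref{lem:AL} show that $0$ is not a nucleus, provided $\ell\ge\ell_0$. Here $\ell_0$ depends on $V_0$, but not on $\eta$ or $\varepsilon$.

By \eqref{eq:bin}, $(1+o(1))NI(f)$ is stochastically dominated by a sum of a bounded number of independent standard exponential variables. Thus
\[
P(0\text{ is a $+$-nucleus})\le\mathrm e^{-(\Gamma(\theta-\eta)-o(1))N},
\]
and we let $\eta\to0$.

\step{Step 4: Lower bound.}
Let $f$ be $(\theta+\eta)$-supercritical with $I(f)\le\Gamma(\theta+\eta)+\eta$. By compactness, some $A_j$ contains $D(0,\ell)$. Take $\varepsilon$ much smaller than $\eta$, and a ball $U$ containing all points within distance $b+2$ of $A_j$. Consider the event that $\hat f_Q\ge\varepsilon^{-d}\int_Qf$ for every $\varepsilon$-cell $Q$ that meets $U$. By \eqref{eq:bin} and Jensen's inequality, its probability is at least $\mathrm e^{-(I(f)+o(1))N}$.

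On this event, we claim that $A^+(\V\cap U)$ contains all the nodes of the cells that meet $A_i$, for each $i\le j$. Indeed, if this holds for some $i<j$, then a node whose cell meets $A_{i+1}$ has at least $N(\theta+\eta-C\varepsilon-o(1))\ge r$ neighbors in $X^+\cup A^+(\V\cap U)$.

So there is a cluster of diameter larger than $\ell$. By Lemma \ref{lem:AL}, one of boundedly many points of $\mathbb G$ is a nucleus. Translation invariance and $\eta\to0$ conclude the proof. \hfill$\square$

\subsection{The sources of the droplets}\label{sec:nuclei}

Fix small constants $\varepsilon_0,\eta_0>0$. An $\varepsilon_0$-cell $Q$ is \emph{$\sigma$-rich} if more than $(1/2+\eta_0)n_Q$ of its nodes lie in $X^\sigma$. This has probability at most $\mathrm e^{-c_0N}$, for some $c_0>0$. We locate a cell by its center. The lemmas below are stated for the sign $+$, and hold for $-$ by symmetry.

For $A\subseteq\V$, let $u_A$ be the function equal, on each $\varepsilon_0$-cell, to the fraction of its initially negative nodes that belong to $A$. On a cell with no such node, we may give $u_A$ either value $0$ or $1$. Let $n_A(x)$ be the number of neighbors of $x$ in $X^+\cup A$. Counting cell by cell, for every node $x$ and every point $x'$ of its cell,
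\begin{align}
n_A(x)/N&\ge\tfrac12+\tfrac12k*u_A(x')-\zeta&&\text{if no $-$-rich cell lies in $D(x,b+1)$,}\label{eq:low}\\
n_A(x)/N&\le\tfrac12+\tfrac12k*u_A(x')+\zeta&&\text{if no $+$-rich cell lies in $D(x,b+1)$,}\label{eq:up}
\end{align}
where $\zeta:=\eta_0+C\varepsilon_0$. We take $\varepsilon_0$ and $\eta_0$ so small that $\zeta<\min\{\kappa/2,c_1/12\}$. By \eqref{eq:up} with $A=\emptyset$,
\begin{equation}\label{eq:start}
\text{a node with $r$ neighbors in $X^\sigma$ is within distance $b+1$ of a $\sigma$-rich cell.}
\end{equation}

\begin{Lemma}\label{lem:grow}
Let $t\ge R$, and suppose that no $-$-rich cell lies in $D(y,t+b+1)$. Suppose that $A$ contains the nodes of $D(y,R)$, and every node $x\in D(y,t)$ with $n_A(x)\ge r$. Then $A$ contains all the nodes of $D(y,t)$.
\end{Lemma}

\noindent{\it Proof.} Suppose that $A$ contains the nodes of $D(y,s)$, with $s\ge R$, and give $u_A$ the value $1$ on cells with no negative node. By \eqref{eq:R}, if $\varepsilon_0$ is small enough, then on $D(y,s+\varepsilon_0)$
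\[
k*u_A\ge1/2-\kappa-C\varepsilon_0\ge\beta+2\kappa.
\]
By \eqref{eq:low}, $A$ contains the nodes of $D(y,\min\{s+\varepsilon_0,t\})$. We conclude by iterating. \hfill$\square$

\medskip
Fix an integer $K>(\Gamma(\theta)+1)/c_0$.

\begin{Lemma}\label{lem:key}
The following holds if $\ell$ is a large enough constant. Let $z$ be a $+$-nucleus such that $D(z,5\ell)$ contains no $-$-rich cell and at most $K$ $+$-rich cells. Then $A^+(\V\cap D(z,4\ell))$ contains all the nodes of a ball of radius $R$ centered in $D(z,3\ell+1)$.
\end{Lemma}

\noindent{\it Proof.} Let $A:=A^+(\V\cap D(z,3\ell))$ and $A':=A^+(\V\cap D(z,4\ell))$. Put $u:=u_A$ and $\bar u:=u_{A'}$, with values $0$ and $1$ respectively on the cells with no negative node. Put $\gamma:=\beta+3\zeta$. In this proof the constants $C$ do not depend on $\ell$.

By \eqref{eq:low}, if $x'\in D(z,4\ell-1)$ and $k*\bar u(x')>\gamma$, then all the nodes in the cell of $x'$ belong to $A'$. Suppose that the conclusion fails. Then the assumptions of Lemma \ref{lem:energy} hold, and so $c_1\int u\le\mathcal E_\gamma(u)$.

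Now build $A$ one node at a time. Suppose that a node $x$ is added and that no $+$-rich cell lies in $D(x,b+1)$. By \eqref{eq:up}, the current function $v$ satisfies $k*v\ge\beta-3\zeta$ on the cell of $x$. By \eqref{eq:incr}, the energy then increases by at most $6\zeta$ times the added mass. The remaining nodes add a total mass of at most $CK$, and hence energy at most $CK$. Thus
\[
c_1\int u\le6\zeta\int u+CK,\qquad\text{and so}\qquad\int u\le CK.
\]
On the other hand, Lemma \ref{lem:AL} provides $\ell/(3b)$ nodes $x\in A$ for which the sets $x+B$ are disjoint. By \eqref{eq:up}, all but $CK$ of them satisfy $\int_{x+B}u\ge\beta/2$. This is a contradiction for large $\ell$. \hfill$\square$

\medskip
From now on $\ell\ge\ell_0$ is fixed as in Lemma \ref{lem:key}. Put $D_0:=6\ell+2b$, so that nuclei at distance larger than $D_0$ occur independently. A $\sigma$-nucleus is a \emph{$\sigma$-leader} if no lexicographically smaller $\sigma$-nucleus lies within distance $D_0$ of it. We define
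\[
\lambda_0:=P(0\text{ is a $+$-nucleus}),\qquad\lambda:=P(0\text{ is a $+$-leader}),\qquad L:=\lambda^{-1/d}.
\]

\begin{Lemma}\label{lem:poisson}
We have $\lambda\le\lambda_0\le C\lambda$, and hence $N^{-1}\log L\to\Gamma(\theta)/d$. The sets of $+$-leaders and $-$-leaders, scaled by $1/L$, converge jointly in distribution to $(\Pi^+,\Pi^-)$. For every fixed $M$, w.h.p.\ every nucleus in $D(0,ML)$ is within distance $D_0$ of a leader of the same sign.
\end{Lemma}

\noindent{\it Proof.} Start from a nucleus $z$, and move repeatedly to a smaller nucleus of the same sign within distance $D_0$. We reach either a leader in $D(z,D_0)$, or a nucleus whose distance from $z$ lies in $(D_0,2D_0]$. For a given $z$, the second possibility has probability at most $C\lambda_0^2$. Thus $\lambda_0\le C\lambda+C\lambda_0^2$. Since $\lambda_0\to0$, the first and the last claims follow.

We use the Poisson approximation of \cite[Theorem 2]{AGG}. Consider finitely many indicators, each independent of the family of those outside its neighborhood. Their joint law differs from that of independent Poisson variables with the same means by at most $C(b_1+b_2)$ in total variation. Here $b_1$ is the sum, over neighboring pairs, of the products of the means, and $b_2$ is the sum, over distinct neighboring pairs, of the means of the products.

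We apply this to the leaders in $D(0,ML)$, for which the neighborhoods have bounded size. Two leaders of the same sign are at distance larger than $D_0$, so they occur together with probability at most $\lambda_0^2$. For opposite signs the same bound follows from Harris' inequality \cite{Ha}, since one nucleus event is increasing in $X^+$ and the other is decreasing. Therefore $b_1+b_2\le CL^d\lambda_0^2\to0$. \hfill$\square$

\subsection{The motion of the fronts}\label{sec:fronts}

Let $e^\sigma(x)$ be the first time at which $x$ has at least $r$ neighbors in state $\sigma$. A node cannot switch to $\sigma$ before $e^\sigma(x)$. If it lies in $X^{-\sigma}$, it cannot have state $\sigma$ before $e^\sigma(x)+Y_x$. We put
\[
a:=\tfrac12\min\{c_0/d,\ \Gamma(\theta)/d^2\}.
\]
Fix $x_1,\dots,x_q$, a large $M$ and $\delta\in(0,1/4)$, and let $\mathcal D:=D(0,ML)$. Constants may now depend on these choices.

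\subsubsection{Choice of the constants and the good event}

Let $\psi$ be a norm, smooth away from $0$, with $(1+\delta)\|\cdot\|\le\psi\le(1+2\delta)\|\cdot\|$. Since $\nabla\psi(x)\cdot x=\psi(x)$, its gradient takes values in the compact set
\[
\mathcal K':=(1+2\delta)\mathcal K\setminus\operatorname{int}\big((1+\delta)\mathcal K\big).
\]
Put $t_1:=\max_B\psi$.

An $\varepsilon$-cell $Q$ is \emph{regular} if, for both signs $\sigma$ and all $s\in[0,\infty]$, the number of nodes $y\in Q\cap X^\sigma$ with $Y_y\le s$ differs from $G(s)n_Q/2$ by at most $\eta n_Q$. By Hoeffding's inequality at finitely many values of $s$, a cell is irregular with probability exponentially small in $N$.

Let $n^\sigma(x,\xi,s)$ be the number of neighbors $y$ of $x$ such that $y\in X^\sigma$ or $Y_y\le\xi\cdot(x-y)+s$. Suppose that all the cells meeting $x+B$ are regular, and that $\xi\in2\mathcal K$. Then $n^\sigma(x,\xi,s)/N$ lies between the two values
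\[
\tfrac12+\tfrac12F(\xi,s\pm C\varepsilon)\pm C(\eta+\varepsilon).
\]
By Lemma \ref{lem:norm} and compactness, we may fix $\varepsilon,\eta,s_1>0$ so that, for such $x$ and large $\rho$,
\begin{equation}\label{eq:slopes}
n^\sigma(x,\xi,s_1)<r\quad\text{if }\xi\in(1-\delta)\mathcal K,\qquad\qquad
n^\sigma(x,\xi,-s_1)\ge r\quad\text{if }\xi\in\mathcal K'.
\end{equation}

Let $\phi_m$ be a smooth probability density supported in $D(0,m)$, obtained by dilating a fixed one. If $g$ is $1$-Lipschitz for $\|\cdot\|$, the Hessian of $g*\phi_m$ is $O(1/m)$. The same is true of $\psi$ near $\{\psi\ge m\}$. We fix $m\ge t_1/\delta$ so large that these functions differ from their first order Taylor expansions by at most $s_1$ within distance $b$ of the base point. We also require $\{\psi\le m\}\supseteq D(0,R)$.

The \emph{bad points} are the centers of the rich $\varepsilon_0$-cells and of the irregular $\varepsilon$-cells. Put $j_0:=\ell+b+1$, and let $J^\sigma$ be the set of points within distance $j_0$ of the center of a $\sigma$-rich cell.

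Cells of a given size are independent, and $L\le\mathrm e^{CN}$. Hence there is $K'$ such that (G3) below holds w.h.p.\ for \emph{every} fixed $\ell'$. We then choose, in this order:
\begin{itemize}
\item $D_1$ such that $\{\psi\le2m\}\subseteq D(0,D_1-j_0-2b-1)$;
\item $\ell'$, large in terms of $K'$, $D_1$, $m$ and $\delta$;
\item $D_2\ge30\ell$, large in terms of $K'D_1$.
\end{itemize}
Let $\mathcal G$ be the event that the following five properties hold.
\begin{enumerate}
\item[(G1)] Every nucleus in $\mathcal D$ is within distance $D_0$ of a leader of the same sign.
\item[(G2)] Every $\sigma$-nucleus in $\mathcal D$ has no $(-\sigma)$-rich cell within distance $D_2$, and at most $K$ $\sigma$-rich cells within distance $5\ell$.
\item[(G3)] Every $\|\cdot\|$-ball of radius $2\ell'$ centered in $\mathcal D$ contains at most $K'$ bad points.
\item[(G4)] $Y_x\le N^2$ for every node $x\in\mathcal D$.
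\item[(G5)] For every $i$, there is no rich cell in $D(Lx_i,2\mathrm e^{aN})$ and no bad point in $D(Lx_i,D_2)$.
\end{enumerate}

We have $P(\mathcal G)\to1$. Indeed, (G1) is in Lemma \ref{lem:poisson}, and (G3)--(G5) follow from union bounds. By Harris' inequality, the first part of (G2) fails with probability at most $CL^d\lambda_0\mathrm e^{-c_0N}\to0$. The second part fails with probability at most $CL^d\mathrm e^{-c_0KN}\to0$.

\subsubsection{No front is faster than a droplet}

Let $\mathcal S^\sigma$ be the union of the set of $\sigma$-nuclei and the complement of $\mathcal D$.

\begin{Proposition}\label{prop:slow}
On $\mathcal G$, for large $\rho$, for both signs $\sigma$ and every node $x\notin J^\sigma$,
\[
e^\sigma(x)\ge(1-2\delta)\dist_*(x,\mathcal S^\sigma)-C.
\]
\end{Proposition}

\step{Step 1: Construction of a barrier.}
Let $U$ and $U'$ be the open neighborhoods of the set of bad points, of radii $j_0+3b$ and $j_0+3b+m$ respectively. Let $O$ be the set of points within distance $m+\sqrt d$ of $\mathcal S^\sigma$. Define $\tau_0(x)$ as the infimum, over the polygonal paths from $O$ to $x$, of the $\|\cdot\|$-length of the part of the path outside $U'$. Put
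\[
\tau:=(1-\delta)\,\tau_0*\phi_m.
\]
The function $\tau_0$ is $1$-Lipschitz for $\|\cdot\|$. Since $\mathcal K$ is convex, $\nabla\tau\in(1-\delta)\mathcal K$ everywhere. Moreover, $\tau$ is constant on each component of $U$, and it vanishes within distance $\sqrt d$ of $\mathcal S^\sigma$.

Cut a path, after its last visit to $O$, into pieces. Each piece ends when it first reaches $\|\cdot\|$-distance $\ell'$ from its starting point. By (G3), a complete piece meets at most $K'$ of the balls that form $U'$. While it is inside these balls, its distance from the starting point ranges over a set of measure at most $\delta\ell'$, by the choice of $\ell'$. So its length outside $U'$ is at least $(1-\delta)\ell'$. It follows that
\[
\tau(x)\ge(1-\delta)^2\dist_*(x,\mathcal S^\sigma)-C.
\]
It remains to prove that $e^\sigma\ge\tau$ at all nodes outside $J^\sigma$.

\step{Step 2: Comparison.}
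Suppose not. The nodes that violate the inequality lie in $\mathcal D$, so there are finitely many. Choose one, $x$, for which $t:=e^\sigma(x)<\tau(x)$ is minimal. Then
\begin{equation}\label{eq:min}
\text{every node $y\notin J^\sigma$ with $e^\sigma(y)<t$ satisfies $e^\sigma(y)\ge\tau(y)$.}
\end{equation}

\noindent{\it Case 1: there is no bad point in $D(x,j_0+b)$.} The neighbors of $x$ lie outside $J^\sigma$, and their cells are regular. Let $y\in X^{-\sigma}$ be a neighbor of $x$ in state $\sigma$ at time $t$. Then $e^\sigma(y)+Y_y\le t$, and $Y_y>0$. By \eqref{eq:min},
\[
Y_y\le\tau(x)-\tau(y)\le\nabla\tau(x)\cdot(x-y)+s_1.
\]
By \eqref{eq:slopes}, fewer than $r$ neighbors of $x$ have state $\sigma$ at time $t$. This contradicts the definition of $t$.

\smallskip
\noindent{\it Case 2: there is a bad point in $D(x,j_0+b)$.} Let $U_0$ be the component of $U$ that contains $x$. On $U_0$ we have $\tau=\tau(x)>t\ge0$. Hence $U_0\subset\mathcal D$, and no $\sigma$-nucleus is within distance $\sqrt d$ of $U_0$.

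Let $H$ consist of $x$ and of the nodes $y\in U_0$ with $e^\sigma(y)<t$. By \eqref{eq:min}, these nodes $y$ lie in $J^\sigma$. Therefore all the neighbors of nodes of $H$ lie in $U_0$. For $y\in H$, every neighbor in state $\sigma$ at time $e^\sigma(y)$ either lies in $X^\sigma$, or lies in $H$ and has a strictly smaller value of $e^\sigma$. By induction, $H\subseteq A^\sigma(\V\cap U_0)$.

By Lemma \ref{lem:AL}, the cluster of $x$ in $A^\sigma(\V\cap U_0)$ has diameter at most $\ell$. The first node added to this cluster has $r$ neighbors in $X^\sigma$. By \eqref{eq:start}, $x\in J^\sigma$, a contradiction. \hfill$\square$

\subsubsection{An undisturbed droplet attains this speed}

\begin{Proposition}\label{prop:fast}
On $\mathcal G$, the following holds for large $\rho$. Let $z$ be a $+$-nucleus. Let $\Sigma(s)$, $0\le s\le\Delta$, be the segment from $z$ to $Lx_i$, parametrized by $\|\cdot\|$-length, and suppose that it lies in $D(0,ML/2)$. Assume that, for every $s$,
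\begin{equation}\label{eq:safe}
e^-(x)>(1+5\delta)s+\delta L\qquad\text{for all nodes }x\in D(\Sigma(s),2\mathrm e^{aN})\setminus J^-.
\end{equation}
Then all the nodes of $D(Lx_i,\mathrm e^{aN})$ have state $+$ at time $(1+5\delta)\Delta+\delta L$.
\end{Proposition}

We start with an observation. Suppose that $e^->t$ at all nodes of $D(x,2b)$. Up to time $t$, none of these nodes switches to $-$. So the number of positive neighbors of each $y\in x+B$ is non-decreasing on $[0,t]$, and $y$ has state $+$ at time $t$ if $y\in X^+$ or $e^+(y)+Y_y\le t$. In this situation, therefore,
\begin{equation}\label{eq:mono}
\text{$e^+(x)\le t$ if at least $r$ neighbors $y$ of $x$ satisfy $y\in X^+$ or $e^+(y)+Y_y\le t$.}
\end{equation}
In particular, by (G4), as long as this condition on $e^-$ holds, each addition of a node in the one-type process is reproduced by the competing process within time $N^2$.

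\step{Step 1: Leaving the nucleus.}
Let $W:=\V\cap D(z,D_2/2+8\ell)$. By (G2) and Lemmas \ref{lem:key} and \ref{lem:grow}, the set $A^+(W)$ contains all the nodes of $D(z,D_2/2)$. By (G2), no node within distance $2b$ of $W$ lies in $J^-$. So \eqref{eq:safe} and \eqref{eq:mono} give
\[
e^+\le t_0:=|W|N^2=o(L)\qquad\text{at all nodes of }D(z,D_2/2).
\]

\step{Step 2: Moving a droplet.}
Write $\Omega(c):=\{x:\psi(x-c)\le m\}$. Let $c$ be at distance at least $D_1$ from all bad points. Suppose that $e^+\le t$ on $\Omega(c)$, and that $e^->t+t_1+m$ at all nodes within distance $2b$ of $\{\psi(\cdot-c)\le2m\}$. We claim that
\begin{equation}\label{eq:step}
e^+(x)\le T(x):=t+t_1+\psi(x-c)-m\qquad\text{if }m<\psi(x-c)\le2m.
\end{equation}
We argue by induction on $\psi(x-c)$. Let $y$ be a neighbor of $x$ with $\psi(y-c)<\psi(x-c)$. Then $e^+(y)\le T(y)$. This follows from the induction hypothesis or, if $y\in\Omega(c)$, from $T(y)\ge t$.

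Put $\xi:=\nabla\psi(x-c)\in\mathcal K'$. If a neighbor $y$ satisfies $Y_y\le\xi\cdot(x-y)-s_1$, then $0<Y_y\le T(x)-T(y)$, and hence $e^+(y)+Y_y\le T(x)$. Now \eqref{eq:slopes} and \eqref{eq:mono} give \eqref{eq:step}.

Consequently, $e^+\le t+(1+\delta)m$ on $\Omega(c')$ whenever $\psi(c'-c)\le m$.

\step{Step 3: Avoiding the bad points.}
Place a closed ball of radius $D_1$ at each bad point of $\mathcal D$. As long as two balls intersect, replace them by a ball that contains both and whose radius is at most the sum of the two radii. No ball is ever made from more than $K'$ points. Indeed, the first such ball would have radius at most $2K'D_1$, contradicting (G3). We end with disjoint balls of radius at most $K'D_1$, which we call obstacles. By (G5), $Lx_i$ lies in none of them.

Follow $\Sigma$, replacing each chord through an obstacle by a shortest arc on its boundary. This is possible because $d\ge2$. If $z$ lies in an obstacle, start at the point where $\Sigma$ leaves it. The resulting curve stays at distance at least $D_1$ from all bad points.

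By (G3), a piece of $\Sigma$ of length $\ell'$ meets at most $K'$ obstacles. By the choice of $\ell'$, the corresponding arcs have total $\psi$-length at most $\delta\ell'$. Hence each point of the curve is within bounded distance of some $\Sigma(s)$ for which the $\psi$-length of the curve up to that point is at most $(1+3\delta)s+C$.

Let $c_0',c_1',\dots$ be points of the curve at consecutive $\psi$-lengths $m$, starting at its initial point and ending at $Lx_i$; the last step may be shorter. By the choice of $D_2$ and Step 1, $e^+\le t_0$ on $\Omega(c_0')$. We show by induction that $e^+\le t_0+j(1+\delta)m$ on $\Omega(c_j')$. If $c_j'$ corresponds to $\Sigma(s)$, this time is at most $(1+5\delta)s+o(L)$. By the choice of $D_1$, the nodes involved in Step 2 for $c=c_j'$ lie outside $J^-$. So \eqref{eq:safe} allows us to apply Step 2, which completes the induction. In particular,
\[
e^+\le(1+5\delta)\Delta+o(L)\qquad\text{at all nodes of }D(Lx_i,R).
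\]

\step{Step 4: Filling the ball.}
Let $W':=\V\cap D(Lx_i,\mathrm e^{aN})$. By (G5) and Lemma \ref{lem:grow}, the one-type process in $W'$, started with the nodes of $D(Lx_i,R)$ already added, reaches all of $W'$. By (G5) again, no node within distance $2b$ of $W'$ lies in $J^-$. By \eqref{eq:safe} and \eqref{eq:mono}, all the nodes of $W'$ have state $+$ after an additional time $(|W'|+1)N^2$. This is $o(L)$ by the choice of $a$. \hfill$\square$

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:take}}

\subsubsection{Proof of Theorem \ref{thm:main}}

Let $\Delta_i^\sigma$ be the $\|\cdot\|$-distance from $Lx_i$ to the set of $\sigma$-leaders. By Lemma \ref{lem:poisson}, the variables $\Delta_i^\sigma/L$ converge jointly to $\dist_*(x_i,\Pi^\sigma)$. For each $i$, the two limits are independent and have continuous laws. Hence, given $\alpha>0$, there are $M_1,g>0$ such that, for large $\rho$, with probability at least $1-\alpha$,
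\begin{equation}\label{eq:gap}
\Delta_i^\pm\le M_1L\quad\text{and}\quad|\Delta_i^+-\Delta_i^-|\ge gL\qquad\text{for all $i$.}
\end{equation}
Choose $M$ so large that the $\|\cdot\|$-balls of radius $M_1L$ around the points $Lx_i$ lie in $D(0,ML/2)$. Choose any $\delta\in(0,1/4)$ with $(1-2\delta)g>7\delta M_1+\delta$.

Assume that \eqref{eq:gap} and $\mathcal G$ hold, and suppose, say, that $\Delta_i^+<\Delta_i^-$. By (G1), $\dist_*(Lx_i,\mathcal S^\sigma)\ge\Delta_i^\sigma-C$ for both signs. Let $\Sigma$ be the segment from the nearest $+$-leader to $Lx_i$. By the triangle inequality,
\[
\dist_*(\Sigma(s),\mathcal S^-)\ge\Delta_i^--(\Delta_i^+-s)-C\ge s+gL-C.
\]
Since $\mathrm e^{aN}=o(L)$, Proposition \ref{prop:slow} and the choice of $\delta$ give \eqref{eq:safe}. By Proposition \ref{prop:fast} and \eqref{eq:stable}, we have $\chi_i=+$, no node of the ball switches after $T_i$, and
\[
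T_i\le(1+5\delta)\Delta_i^++\delta L.
\]
By (G5), the ball meets neither $J^+$ nor $J^-$. So Proposition \ref{prop:slow}, applied to both signs, gives
\[
S_i\ge(1-2\delta)\Delta_i^+-o(L).
\]
Also $S_i\le T_i$, because by (G5) the ball is not unanimous at time $0$. The case $\Delta_i^-<\Delta_i^+$ is symmetric. The claim follows by letting $\rho\to\infty$, then $\delta\to0$, and finally $\alpha\to0$. \hfill$\square$

\subsubsection{Proof of Theorem \ref{thm:take}}

We use the constants and the scale $L$ of the threshold $\theta=\theta_+$, with $q=1$ and $x_1=0$. Fix $\theta'\in(\theta_+,\min\{\theta_-,3/4\})$, and take $\ell$ large enough for Proposition \ref{prop:ld} to hold at $\theta'$ as well. Define $e^+$, $A^+$ and the $+$-nuclei with the threshold $r_+$. Define $e^-$, $A^-$ and the $-$-nuclei with the threshold $r':=\lceil\theta'N\rceil$.

Since $r'\le r_-$, a node of $X^+$ still cannot become negative before $e^-(x)+Y_x$, and no node can switch to $-$ before $e^-(x)$. Since $r'\ge r_+$, the statements \eqref{eq:stable} and \eqref{eq:start} and the first inequality in \eqref{eq:slopes} remain valid for the negative opinion. Hence the proofs of Propositions \ref{prop:slow} and \ref{prop:fast} apply unchanged.

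By Proposition \ref{prop:ld}, $\Gamma(\theta')>\Gamma(\theta_+)$. So w.h.p.\ there is no $-$-nucleus in $\mathcal D$, and $P(\mathcal G)\to1$ as before. Given $\alpha>0$, the convergence of the $+$-leaders in Lemma \ref{lem:poisson} provides $M_1$ such that, with probability at least $1-\alpha$, there is a $+$-nucleus within $\|\cdot\|$-distance $M_1L$ of the origin. Take $\delta=1/5$ and $M$ large in terms of $M_1$. Since $\mathcal S^-$ is now the complement of $\mathcal D$, Proposition \ref{prop:slow} gives \eqref{eq:safe}. Proposition \ref{prop:fast} and \eqref{eq:stable} conclude the proof. \hfill$\square$

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:norm}}

For exponential delays, $G$ is continuous, and so is $F$. For unit delays, $F(\xi,s)$ is the volume of $\{z\in B:\xi\cdot z\ge1-s\}$. When $|s|<1$, the set $\{z:\xi\cdot z=1-s\}$ is null, even for $\xi=0$. Continuity follows by dominated convergence.

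Fix $\xi\neq0$. As $t$ grows from $0$ to $\infty$, $F(t\xi,0)$ increases from $0$ to $1/2$, and it increases strictly once it is positive. Since $0<\beta<1/2$, the set $\mathcal K$ is closed, contains a neighborhood of $0$, and contains no ray from $0$. For the same reason, $F(\cdot,0)<\beta$ in its interior. It is symmetric because $B=-B$. It remains to prove that $\mathcal K$ is convex, which then also gives its boundedness.

We use Busemann's theorem \cite{Bu}, in the form due to Ball \cite{Ba}: if $g:\R^{d+1}\to[0,\infty)$ is even and log-concave with $0<\int g<\infty$, then $v\mapsto|v|\big/\int_{v^\perp}g$ extends to a norm on $\R^{d+1}$.

For both choices of $G$, the function $g(z,s):=\ind_B(z)(1-G(|s|))$ satisfies these assumptions. Take $v=(\xi,-1)$. The hyperplane $v^\perp$ is the graph $s=\xi\cdot z$, whose area element is $|v|\,\mathrm dz$. Using $B=-B$, we get
\[
\frac1{|v|}\int_{v^\perp}g=\int_B\big(1-G(|\xi\cdot z|)\big)\,\mathrm dz=1-2F(\xi,0).
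\]
Thus $\xi\mapsto(1-2F(\xi,0))^{-1}$ is convex, and $\mathcal K$ is one of its sub-level sets. \hfill$\square$

\end{document}
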